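\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cQ{\mathcal Q}
\def\cM{\mathcal M}
\def\sC{\mathsf C}
\def\sS{\mathsf S}
\def\eps{\varepsilon}
\def\Cov{\operatorname{Cov}}
\newcommand{\wk}[1]{\,{:}#1{:}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Gibbs dynamics on three dimensional domains]{The cubic wave equation with Gibbs data on a three dimensional domain: a global existence result}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the renormalized defocusing cubic wave equation on any smooth bounded domain of $\R^3$, with Dirichlet boundary condition, has a global flow which preserves the $\Phi^4_3$ Gibbs measure. No symmetry and no geometric assumption on the boundary are needed. The flow is the limit of the spectral Galerkin flows. We compare two such flows through the classical KMS identity, and we bound their linearizations by an induction on the truncation.
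\end{abstract}
\maketitle

\section{Introduction}

In \cite{BDNY}, Bringmann, Deng, Nahmod and Yue constructed a global flow for the cubic wave equation on $\mathbb T^3$ which leaves the $\Phi^4_3$ measure invariant. In the presence of a boundary, three dimensional Gibbs data have been treated on the ball under a radial assumption, by Burq and Tzvetkov \cite{BT} and by Bourgain and Bulut \cite{BB}. That assumption makes the measure one dimensional and removes the need for renormalization. Our purpose is to treat an arbitrary smooth bounded domain $\Omega\subset\R^3$, without symmetry. We study
\begin{equation}\label{eq}
(\partial_t^2-\Delta)\phi+\phi^3-\infty\cdot\phi=0,\qquad \phi|_{\R\times\partial\Omega}=0,
\end{equation}
where $\phi$ is real valued and the renormalization is understood as follows.

Let $D=\sqrt{-\Delta}$, with orthonormal Dirichlet eigenfunctions $e_j$ and $De_j=\lambda_je_j$. Set $H^\sigma=D^{-\sigma}L^2(\Omega)$ and $\cH^\sigma=H^\sigma\times H^{\sigma-1}$. Fix an even $\chi\in C_0^\infty(-1,1)$, nonincreasing on $\R_+$ and equal to $1$ on $[0,1/2]$. Put
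$$
S_N=\chi(D/N),\quad \phi_N=S_N\phi,\quad C_N=S_N^2D^{-2},\quad a_N(x)=C_N(x,x),\quad \beta_N=\frac{3\log N}{8\pi^2},
$$
$$
V_N(\phi)=\int_\Omega\frac14(\phi_N^4-6a_N\phi_N^2+3a_N^2)+\frac{\beta_N}2(\phi_N^2-a_N).
$$
Let $E_N$ be the real span of the $e_j$ with $\lambda_j\le N$. On $\cE_N=E_N\times E_N$, with variable $u=(\phi,p)$, consider the ODE
\begin{equation}\label{ode}
\partial_t\phi=p,\qquad \partial_tp=\Delta\phi-S_N\big(\phi_N^3-3a_N\phi_N+\beta_N\phi_N\big).
\end{equation}
Its Hamiltonian $H_N=\frac12\|p\|^2+\frac12\|D\phi\|^2+V_N$ is coercive. Its flow $\Phi_N(t)$ is therefore global, and by Liouville's theorem it preserves the probability measure $\mu_N=\mathcal Z_N^{-1}e^{-H_N}du$. We prove the following statement.

\begin{theorem}\label{thm}
Let $\Omega\subset\R^3$ be a smooth bounded domain and let $\sigma<-1/2$. The measures $\mu_N$ converge weakly on $\cH^\sigma$ to a probability measure $\mu$. There is a measurable map
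$$
u_0\longmapsto\Phi(\cdot)u_0\in C(\R,\cH^\sigma),
$$
defined $\mu$ almost everywhere, with the following property. If $u_N(0)$ has law $\mu_N$ and converges in probability in $\cH^\sigma$ to $u_0$, then for every $T>0$
$$
\sup_{|t|\le T}\|\Phi_N(t)u_N(0)-\Phi(t)u_0\|_{\cH^\sigma}\longrightarrow0\quad\text{in probability}.
$$
Moreover each $\Phi(t)$ preserves $\mu$, and $\Phi(t+t')=\Phi(t)\Phi(t')$ holds $\mu$ almost everywhere.
\end{theorem}

\begin{remark}
Data $u_N(0)$ as in the statement exist by Skorokhod's theorem, and the flow does not depend on their choice. It solves \eqref{eq} in the sense that the nonlinearity in \eqref{ode} converges, as a space-time distribution, to $-(\partial_t^2-\Delta)\phi$. In \cite{BDNY} the truncated flows are applied to data of law $\mu$. Here they are applied to data of law $\mu_N$, and we only claim convergence in probability.
\end{remark}

\begin{remark}
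As far as we know, the result is new for every $\Omega$, including the ball. Wave equations with Gibbs data on closed surfaces were studied in \cite{ORT}. The parabolic $\Phi^4_3$ model was studied on closed manifolds in \cite{BDFT}, and on a cube in \cite{GH}. The proof in \cite{BDNY} relies on Fourier series and lattice point counting. On a domain these tools are absent, and glancing rays cause losses in the dispersive and Strichartz estimates \cite{ILP}. We use no parametrix near the boundary.
\end{remark}

\begin{remark}
As in \cite{Bo,BT}, we carry fixed time estimates along trajectories by the invariance of $\mu_N$, and the smooth truncation $S_N$ is the one of \cite{BT}. Lemma~\ref{entropy} is a form, with a loss $N^\eps$, of the variational estimate of Barashkov and Gubinelli \cite{BG}. Proposition~\ref{conc} combines the iterated Poincar\'e inequalities of \cite{AW} with random tensor estimates as in \cite{DNY,BLNH}. Formula \eqref{polch} is a version of Polchinski's equation. For the KMS identity we refer to \cite{AS}. Conditioning a Hamiltonian system on its low modes is the idea of optimal prediction \cite{CHK}.
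\end{remark}

Section~2 contains the deterministic tools, and Section~3 the estimates on $\mu_N$. In Section~4 we show that two truncated flows are close as long as they have moderate Lipschitz constants. Section~5 estimates time averages of the linearized operator. In Section~6 we deduce that a Lipschitz bound passes from the truncation $n$ to the truncation $n^{3/2}$. The global flow is constructed in Section~7.

\section{Notation and deterministic estimates}

Functions on $\Omega$ are extended by zero, and $d(x)=\operatorname{dist}(x,\partial\Omega)$. We write $\|\cdot\|$ for the $L^2$ norm and for operator norms. Let $\Pi_M=1_{D\le M}$, and let $1=\sum_KP_K$, $K=1,2,4,\dots$, be a smooth dyadic decomposition of the spectrum of $D$. We denote by $\Delta_K$ the Littlewood--Paley projectors of $\R^3$, and $\|f\|_{C^s}=\sup_KK^s\|\Delta_Kf\|_\infty$. The operator whose kernel is the product of the kernels of $A$ and $B$ is $A\odot B$. If $G$ is a function of $D$, then $G^0$ is the same function of $\sqrt{-\Delta}$ on $\R^3$. We often drop the index $N$, and we set
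$$
\cN=\phi_N^3-3a_N\phi_N+\beta_N\phi_N,\qquad W=3\phi_N^2-3a_N+\beta_N,
$$
so that $\nabla V=S\cN$ and $\nabla^2V=SWS$. We use two norms on $\cE_N$: the Euclidean norm $|u|^2=\|D\phi\|^2+\|p\|^2$, and the norm of $\cH=\cH^{1/2}$.

We write $Y\prec B$, or $Y=O_\prec(B)$, if $\|Y\|_{L^q}\le C_{q,\eps}N^\eps B$ for all $q<\infty$ and $\eps>0$. A quantity is \emph{negligible} if it is $\prec N^{-m}$ for every $m$. Such bounds are stable under suprema over $N^C$ variables. Our quantities are Lipschitz in their continuous parameters, with constants polynomial in $N$ and $|u|$, so suprema over these parameters are also allowed. For the same reason dyadic sums have $O(\log N)$ relevant terms, and endpoint product laws in Besov spaces hold with a logarithmic loss.

Since $V\ge-CN^2$ and $V$ has Gaussian mean zero, $|u|\prec N^C$ under $\mu_N$. Hence, for $Y$ bounded by $B(N+|u|)^C$, the relation $Y\prec B$ follows once the event $|Y|>N^\eps B$ has negligible probability for every $\eps>0$.

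\begin{lemma}\label{kernel}
Let $\varphi$ range in a bounded set of even functions of $C_0^\infty(\R)$. For all $m$ and $\gamma$,
\begin{equation}\label{k0}
|\partial_{x,y}^\gamma\varphi(D/K)(x,y)|\lesssim K^{3+|\gamma|}(1+K|x-y|)^{-m},
\end{equation}
with an extra factor $\min(1,Kd(x))$ if $\gamma=0$. Suppose that $\varphi$ vanishes in a fixed neighbourhood of $0$, and let $G_K=\varphi(D/K)e^{itD}$. If $|t|\le d(x)/2$, then
\begin{align*}
|\partial^\gamma_{x,y}(G_K-G_K^0)(x,y)|&\lesssim K^{3+|\gamma|}(1+Kd(x))^{-m}(1+K|x-y|)^{-m},\\
|G^0_K(x,y)|&\lesssim K^3(1+K|x-y|)^{-1}\big(1+K\big||x-y|-|t|\big|\big)^{-m}.
\end{align*}
\end{lemma}

\begin{proof}
Write an even multiplier $f(D)$ as $\frac1{2\pi}\int\hat f(r)\cos(rD)dr$. The bound \eqref{k0} is the standard consequence of finite propagation speed and elliptic regularity \cite{CGT}. The extra factor comes from the boundary condition. For $G_K$, the part $|r|\le\frac34d(x)$ of the integral is the same in $\Omega$ and in $\R^3$. The other part is estimated like \eqref{k0}, with the gain $(1+Kd(x))^{-m}$. Finally $G_K^0=-\hat f'(r)/(4\pi^2r)$ with $r=|x-y|$ and $f(\lambda)=\varphi(\lambda/K)e^{it|\lambda|}$.
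\end{proof}

Let us list some consequences. We have
\begin{equation}\label{cov}
|C_N(x,y)|\lesssim(|x-y|+N^{-1})^{-1},\qquad \|C_N^{\odot3}\|\lesssim\log N,\qquad 0\le C_N\le(-\Delta_{\R^3})^{-1},
\end{equation}
the last inequality in the sense of forms. Set $\sC_t=C_N\cos(tD)$. For $|t|\le d(x)/2$,
\begin{equation}\label{disp}
\sup_y|G_K|\lesssim\frac{K^3}{1+K|t|},\qquad\int|G_K|dy\lesssim1+K|t|,\qquad|\partial^\gamma_{x,y}(\sC_t-\sC_t^0)|\lesssim d(x)^{-1-|\gamma|}.
\end{equation}
Putting the highest frequency in $L^1$ and the other two in $L^\infty$, we get for $K_i\le2N$
\begin{equation}\label{triple}
\int_{|t|\le d(x)/2}\int|G_{K_1}G_{K_2}G_{K_3}|\,dy\,dt\lesssim\frac{(K_1K_2K_3)^2}{\max K_i}\log N .
\end{equation}
We shall also use the following fact, obtained by writing $P_K=P_KD^{-2m}(-\Delta)^m$.

\smallskip
\noindent(L) \emph{If $f\in C_0^\infty(\Omega)$ satisfies $|\partial^\gamma f|\le C_\gamma N^C\Lambda^{|\gamma|}$ and $K\ge N^\eps\Lambda$, then $P_Kf$ is negligible.}
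\smallskip

The next lemma says that free waves spend little time near the boundary. We write $\partial_\nu=\nabla d\cdot\nabla$.

\begin{lemma}\label{rellich}
Let $h(t)=e^{\pm itD}h_0$ with $h_0=\Pi_{2L}h_0$. Then
$$
\int_0^1\|\partial_\nu h\|^2_{L^2(d\le b)}dt\lesssim bL^2\|h_0\|^2,\qquad\int_0^1\|h\|^2_{L^2(d\le b)}dt\lesssim b^3L^2\|h_0\|^2,
$$
the first for $b\le b_0(\Omega)$ and the second for all $b>0$.
\end{lemma}

\begin{proof}
Let $\nabla\Psi=\psi(d)\nabla d$, where $\psi(r)=r/(r+b)$ for $r\le2b_0$ and $\psi$ is cut off smoothly beyond. Multiply the wave equation by $\nabla\Psi\cdot\nabla\bar h+\frac12\Delta\Psi\,\bar h$. There is no boundary term, since $\psi(0)=0$. The terms at $t=0,1$ and the curvature terms are bounded by the energy, by Hardy's inequality and $\psi+r|\psi'|+r^2|\psi''|\lesssim1$. In normal coordinates $(r,x')$ we obtain
$$
\iiint_{r\le2b_0}\Big(\frac b{(r+b)^2}|\partial_rh|^2-\frac32\frac b{(r+b)^4}|h|^2\Big)dr\,dx'dt\lesssim L^2\|h_0\|^2 .
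$$
If $f(0)=0$, an integration by parts gives $\int_0^R(r+b)^{-2}|f'|^2\ge\frac94\int_0^R(r+b)^{-4}|f|^2$. Since $\frac32<\frac94$, both estimates follow for $b\le b_0$. The second is trivial for $b\ge b_0$.
\end{proof}

We end with two estimates of Young type at the exponent $1/2$.

\begin{lemma}\label{young}
Let $b(t)$, $0\le t\le1$, be matrices with $\|b\|\le N^C$. Suppose $\|\int_Ib\|\le\varkappa|I|^{1/2}$ for $|I|\le\tau$, where $\varkappa\ge N^{-C}$.
\begin{enumerate}
\item If $\varkappa\tau^{1/2}\le(\log N)^{-2}$ and $N$ is large, the propagator of $y'=by$ over an interval $I$ with $|I|\le\tau$ is $1+\int_Ib+O(\varkappa^2|I|\log N)$.
\item If $\tau=1$, and $f,g$ have $C^{1/2}$ norm at most $1$ and Lipschitz constant at most $N^C$, then $\|\int_Ifbg\|\lesssim\varkappa\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U(I)$ be the propagator and $R(I)=U(I)-1-\int_Ib$. If $I_1,I_2$ are the halves of $I$, then $R(I)=R(I_1)+R(I_2)+(U(I_2)-1)(U(I_1)-1)$. The bound $\|R(I)\|\le\varkappa^2|I|$ is trivial for $|I|\le N^{-C'}$. Each of the $O(\log N)$ doublings then adds $2\varkappa^2|I|$. For (2), consecutive dyadic Riemann sums differ by $O(\varkappa)$, and the one of mesh $N^{-C'}$ is within $\varkappa$ of the integral.
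\end{proof}

\section{Probabilistic estimates}

Let $\dot C_s=s\partial_sC_s\ge0$. Let $\omega$ be a standard Brownian motion in $E_N$, with time $\log s$ and $\lambda_1\le s\le2N$. Set
$$
X^s=\int^s\dot C^{1/2}d\omega,\qquad X=X^{2N},\qquad y_s=\dot C_s^{1/2}S\wk{(SX^s)^3},\qquad Y=\int\dot C_s^{1/2}y_s\frac{ds}s .
$$
Thus $X$ is the free field on $E_N$. Let $p$ be an independent white noise on $E_N$. We denote by $\nu$ the law of $\mathbf u=(X-Y,p)$, and we put $X_N=SX$, $Y_N=SY$. Hypercontractivity and \eqref{cov} give $\|\wk{(SX^s)^k}\|_\infty\prec s^{k/2}$ and
\begin{equation}\label{g1}
\|X_N\|_{C^{-1/2}}+\|\wk{X_N^2}\|_{C^{-1}}+\|Y_N\|_{C^{1/2}}+\|Y_N\|_{H^{1/2}}\prec1,\qquad\E\ip Ye^2\prec\|D^{-2}e\|^2 .
\end{equation}
For a variation $\delta\omega$ in the Cameron--Martin space, differentiating $Y$ gives
\begin{equation}\label{mall}
\|\delta Y\|_{H^1}\lesssim\Big(\int s^{-1}\|\wk{(SX^s)^2}\|_\infty\frac{ds}s\Big)\sup_s\|\delta X^s\|=O_\prec(1)\sup_s\|\delta X^s\| .
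\end{equation}

\begin{lemma}\label{wick}
Take either $\Gamma=S^2\dot C_s$ and $X'=SX^s$, or $s=N$, $\Gamma=\dot C_N$ and $X'=X_N$. Let $C'$ be the covariance of $X'$, and $b=\int_{\R^3}\Gamma^0(C'^0)^2=O(1)$. Then
\begin{equation}\label{w1}
\|\wk{X_N^2}\Gamma\wk{X'^3}-6bX'\|_{H^{-1}}\prec s^{-1/2}.
\end{equation}
In particular $\|\wk{X_N^2}Y_N\|_{H^{-1}}\prec1$. In the second case $b=1/(48\pi^2)$, and
\begin{equation}\label{w2}
\|\wk{X_N^2}\Gamma\wk{X_N^2}-2b\|_{H^{-1/2}}+\|X_N\Gamma\wk{X_N^3}\|_{H^{-1/2}}\prec N^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
The cross covariance of $X_N$ and $X'$ is $C'$. Consider the term with $j$ contractions in the Wick expansion of $\ip{\wk{X_N^k}\Gamma\wk{X'^l}}h$. By \eqref{k0} and \eqref{cov} its variance is at most
$$
Cs^{2j-4}\|h\|^2\int_{|z|\le C}(|z|+N^{-1})^{j-k}(|z|+s^{-1})^{j-l}dz .
$$
For $j=0,1$ and $(k,l)=(2,3),(2,2),(1,3)$ this is $\prec s^{-2}\|h\|^2$.

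In \eqref{w1}, the frequencies below $s$ of the fifth and third chaos therefore contribute $s^{-1/2}$. For $K\ge s$, the paraproduct decomposition gives $\|\Delta_K(\wk{X_N^2}\Gamma\wk{X'^3})\|_\infty\prec Ks^{-1/2}$. This controls the high frequencies of each chaos. The first chaos is $6\mathsf KX'$ with $\mathsf K=\Gamma\odot C'\odot C'$. We have $|\mathsf K|\lesssim s^3(1+s|x-y|)^{-m}$, and Lemma~\ref{kernel} gives $\int\mathsf K\,dy=b+O((1+sd(x))^{-1})$. By Hardy's inequality $\|(\mathsf K-b)f\|\lesssim s^{-1}\|f\|_{H^1}$. By duality $\|(\mathsf K-b)X'\|_{H^{-1}}\prec s^{-1/2}$.

In \eqref{w2}, the centred parts are $\prec N^{-1}$ in $H^{-2}$ and $\prec1$ in $L^2$, and we interpolate. The mean is $2(\int\mathsf K\,dy-b)$, which is $O(N^{-1/2})$ in $L^2$. Finally, write $C_N^0(z)=Nc(N|z|)$, where $rc(r)\to1/(4\pi)$ at infinity. Then $3b=4\pi[(rc)^3]_0^\infty=1/(16\pi^2)$.
\end{proof}

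\begin{lemma}\label{entropy}
Let $\eps,m>0$ and let $N$ be large. If $\mu_N(A)\ge N^{-m}$, one can realize $\mathbf u$ and a random $Z\in\cE_N$ on one probability space so that $\mathbf u+Z\in A$ almost surely and $\E|Z|^2\le N^\eps$.
\end{lemma}

\begin{proof}
We use F\"ollmer's representation of the entropy \cite{Le}. Let $\gamma$ be the law of $X$. For an adapted drift $\theta$, the law of $X+\int\dot C^{1/2}\theta$ has entropy at most $\frac12\E\int\|\theta\|^2$ with respect to $\gamma$. Every law of finite entropy is obtained in this way with equality. The momentum is treated in the same way, with an independent Brownian motion and no term $y$, so we omit it.

Apply the representation to $\mu_N(\cdot|A)$, and write $\theta=z-y$ and $Z=\int\dot C^{1/2}z$. Then $|Z|^2\le\int\|z\|^2$. The drift $-y$ gives $\log\E e^{-V(X)}\ge-\E V(X-Y)-\frac12\E\int\|y\|^2$. Hence
$$
\log\frac1{\mu_N(A)}\ge\E\Big[\frac12\int\|z\|^2-\int\ip yz+V(X-Y+Z)-V(X-Y)\Big].
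$$
Since $\wk{(SX^s)^3}$ is a martingale, $\E\int\ip yz=\E\ip{\wk{X_N^3}}{Z_N}$. Evaluating $\cN$ and $W$ at $X-Y$, we find
$$
m\log N\ge\E\Big[\frac{|Z|^2}2+\frac{\|Z_N\|_4^4}4+\ip{\cN-\wk{X_N^3}}{Z_N}+\frac12\int WZ_N^2+\int(X_N-Y_N)Z_N^3\Big].
$$
By \eqref{g1} and Lemma~\ref{wick}, $\|\cN-\wk{X_N^3}\|_{H^{-1}}+\|W\|_{C^{-1}}\prec1$. Moreover
$$
K\|\Delta_KZ_N^2\|_1\lesssim\|Z_N\|\,|Z|,\qquad K^{1/2}\|\Delta_KZ_N^3\|_1\lesssim\|Z_N\|_4^{5/2}|Z|^{1/2}.
$$
By Young's inequality the last three terms are absorbed by the first two, up to an error $O_\prec(1)$.
\end{proof}

Let $T$ be a $j$-linear map on $(\cE_N,|\cdot|)$ with matrix values. A \emph{flattening} of $T$ is the matrix obtained, in an orthonormal basis, by attaching each of the $j$ arguments either to the row index or to the column index. We denote by $[T]$ the largest norm of a flattening. It is at most the Hilbert--Schmidt norm of $T$.

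\begin{proposition}\label{conc}
Let $F$ be a polynomial of bounded degree on $\cE_N$, with values in matrices of size at most $N^C$. Under $\mu_N$ and under $\nu$,
$$
\|F-\E_\nu F\|\prec\sum_{j\ge1}[\E_\nu\nabla^jF].
$$
If $F$ is polynomially bounded, the right hand side may be replaced by any $B\ge N^{-C}$ such that $\sup_{|Z|\le R}[\nabla F(\mathbf u+Z)]\prec R^CB$ for $1\le R\le N$.
\end{proposition}

\begin{proof}
Pisier's inequality \cite{Pi} states that $\|G(\omega)-\E G\|_{L^q}\le\frac\pi2\|\nabla G(\omega)\omega'\|_{L^q}$ for a Banach valued function $G$ of a Gaussian $\omega$, where $\omega'$ is an independent copy. Apply it to $F(\mathbf u)$. Given $\omega$, the vector $\nabla\mathbf u\,\omega'$ is Gaussian, with covariance $O_\prec(1)$ by \eqref{mall}.

The noncommutative Khintchine inequality (see \cite{BLNH}) bounds the $L^q$ norm of $\|\sum g_iA_i\|$, for standard Gaussians $g_i$, by $C\sqrt{q+\log N}$ times the larger of the norms of the row and of the column $(A_i)$. Using also the mean value theorem in $Z$, we get
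$$
\Big\|\sup_{|Z|\le R}\|F(\mathbf u+Z)-\E_\nu F\|\Big\|_{L^q}\le C_{q,\eps}N^\eps R\,\Big\|\sup_{|Z|\le R}[\nabla F(\mathbf u+Z)]\Big\|_{L^{2q}}.
$$
We iterate this on the two flattenings of $\nabla F$. Taking $Z=0$ gives the claims for $\nu$.

For $\mu_N$, let $A$ be the set where the claimed bound fails by a factor $N^{C\eps}$. With probability at least $3/4$, no point $\mathbf u+Z$ with $|Z|\le N^\eps$ lies in $A$. By Lemma~\ref{entropy}, $\mu_N(A)<N^{-m}$.
\end{proof}

For $u\in\cE_N$ we introduce the truncated free wave $\xi(t)=S(\cos(tD)\phi+D^{-1}\sin(tD)p)$. Under $\nu$, its covariance is $C_N$ plus a form bounded by $O_\prec(1)S^2D^{-4}$, by \eqref{g1}. In particular
\begin{equation}\label{mean}
\|\E_\nu\xi(t)^2-a_N\|_\infty\prec1,\qquad\|\E_\nu W\|_\infty\prec1.
\end{equation}

\begin{lemma}\label{static}
Under $\mu_N$ and under $\nu$, for deterministic $e$ and $f$,
\begin{gather}
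\ip{\xi(t)}f\prec\|f\|_{\dot H^{-1}(\R^3)},\qquad\|\phi_N\|_{C^{-1/2}}\prec1,\qquad\|P_Ku\|_\cH\prec K,\label{s1}\\
\sup_{g\in W_0^{1,1}(\Omega)}\frac{|\int Wg|}{\|\nabla g\|_1}\prec1,\qquad|\ip{\nabla V}e|+\|SWSe\|_{H^{-1}}\prec\|e\| .\label{s2}
\end{gather}
Moreover
\begin{equation}\label{s3}
|\E_\nu\ip{\nabla V}e\ip\phi{e'}|\prec\|e\|\,\|D^{-2}e'\| .
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{s1}, \eqref{s2} and $\|W\|_{C^{-1}}\prec1$ follow from Proposition~\ref{conc}, with Hilbert--Schmidt norms computed by \eqref{cov} and \eqref{mean}. In \eqref{s3}, the contribution of $Y$ is bounded by the Cauchy--Schwarz inequality and \eqref{g1}. For that of $X$, Gaussian integration by parts gives $\E\ip{SWSe}{D^{-2}e'-\delta Y}$, where $\delta X^s=C_se'$. We conclude by \eqref{mean}, \eqref{mall} and \eqref{s2}.
\end{proof}

The dependence of $\mu_N$ on $N$ will be governed by
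$$
r_N=-\frac12\ip\cN{\dot C_N\cN}+\frac{\dot\beta}2\int(\phi_N^2-a_N),\qquad\dot\beta=\frac3{8\pi^2}.
$$

\begin{lemma}\label{rN}
Under $\mu_N$, for $M\lesssim N^{3/4}$,
$$
|r_N-\E_\nu r_N|+\|\nabla r_N\|_{H^{-1}}+\|\Pi_M\nabla r_N\|_{H^{-1/2}}\prec N^{-1/20}.
$$
\end{lemma}

\begin{proof}
We have $\nabla r_N=-S(W\dot C_N\cN-\dot\beta\phi_N)$. By Lemma~\ref{entropy} and Proposition~\ref{conc} it suffices to bound this for $\phi_N=X_N+Q$, where $Q=Z_N-Y_N$ and $|Z|\le N^\eps$. Up to powers of $N^\eps$, $Q$ is bounded in $H^{1/2}\cap L^6$ and $\|Q\|_\infty\le N^{1/2}$. Expand in $Q$, using $\|\dot C_N\|_{L^p\to L^p}\lesssim N^{-2}$.

The terms of degree at least two, and those containing $\beta_N$, are $\prec N^{-1/2}$ in $L^2$. Since $\dot\beta=18b$, the term of degree zero is $\prec N^{-1/2}$ in $H^{-1}$, by \eqref{w1}. Its projection $\Pi_M$ is thus $\prec N^{-1/8}$ in $H^{-1/2}$.

The term of degree one is
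$$
9\wk{X_N^2}\dot C_N(\wk{X_N^2}Q)+6QX_N\dot C_N\wk{X_N^3}-\dot\beta Q,
$$
which is $\prec\|Q\|$ in $L^2$. We may therefore replace $Q$ by $Q'=S_{N^{1/10}}Q$, at the cost $N^{-1/20}$. Now $\|Q'\|_{W^{1,\infty}}\prec N^{3/20}$, so commuting $Q'$ with $\dot C_N$ costs $N^{-17/20}$. What remains is $Q'$ times a combination of the functions in \eqref{w2}. It is $\prec N^{3/20-1/4}$ in $H^{-1/2}$.
\end{proof}

\section{Comparison of two truncations}

Let $n$ be large, $M\le n/2$ and $v=\Pi_Mu$. For real $m\ge n$, let $\bar\mu_m$ be the law of $v$ under $\mu_m$. Its density with respect to the Gaussian measure is proportional to $e^{-\bar V_m}$, where $\bar V_m(v)=-\log\E e^{-V_m}$ and the expectation is over the Gaussian modes above $M$. A dot stands for $m\partial_m$. We have
$$
\dot V_m=\int\cN\,\dot S_m\phi-\frac12\dot a_mW+\frac{\dot\beta}2(\phi_m^2-a_m).
$$
The field $\dot S_m\phi$ involves only modes above $M$. Integrating it by parts cancels the second term and gives
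\begin{equation}\label{polch}
m\partial_m\bar V_m(v)=\E_{\mu_m}[\dot V_m|v]=\E_{\mu_m}[r_m|v].
\end{equation}
By H\"older's inequality and Lemma~\ref{rN}, $|m\partial_m\bar\mu_m(A)|\le C_qm^{-1/25}\bar\mu_m(A)^{1-1/q}$. Hence
\begin{equation}\label{tv}
|\bar\mu_m(A)^{1/q}-\bar\mu_n(A)^{1/q}|\le C_qn^{-1/25}\qquad(m\ge n,\ q\ge1).
\end{equation}

From now on $n\le N\le n^{3/2}$ and $M=M(n)=C_1n^{3/4}$. For $n\le m\le N$ we have $\nabla^2V_m\ge-3\sup a_m\ge-Cn^{3/2}$. If $C_1$ is large, $H_m$ is therefore uniformly convex in the modes above $M$. The Brascamp--Lieb inequality \cite{BL} gives
\begin{equation}\label{bl}
\operatorname{Var}_{\mu_m}(F|v)\le2\,\E_{\mu_m}\big[\|(1-\Pi_M)\nabla_\phi F\|_{H^{-1}}^2+\|(1-\Pi_M)\nabla_pF\|^2\,\big|\,v\big].
\end{equation}
Convexity also shows that the conditional moments of $|u|$ are polynomial in $N$ and $|v|$. With \eqref{tv}, this has a useful consequence. For a polynomially bounded function, a bound $\prec B$ under $\mu_m$, with $B\ge N^{-C}$, remains true when $v$ has law $\bar\mu_N$ and $u$ has law $\mu_m(\cdot|v)$.

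Let $\pi$ be the law of the following pair $(u,u')\in\cE_N\times\cE_n$. We draw $v$ from $\bar\mu_N$, and then independently $u$ from $\mu_N(\cdot|v)$ and $u'$ from $\mu_n(\cdot|v)$. In the next statement, gradients are measured in the norm dual to $\cH$.

\begin{proposition}\label{kms}
Let $F,F'$ be compactly supported Lipschitz functions on $\cE_N,\cE_n$, and set $F_t=F\circ\Phi_N(t)$, $F'_t=F'\circ\Phi_n(t)$. Let $I\subset[-1,1]$ be an interval and $B\ge1$. Suppose that for $t\in I$ the quantity $|F_t|+\|\nabla F_t\|$ is at most $N^C$, and is $\prec B$ under $\mu_N$. Suppose the same for $F'_t$ under $\mu_n$. Then the oscillation of $\E_\pi[F_t(u)F'_t(u')]$ on $I$ is $O(n^{-1/25}B^2)$.
\end{proposition}

\begin{proof}
Let $\{F,G\}=\ip{\nabla_\phi F}{\nabla_pG}-\ip{\nabla_pF}{\nabla_\phi G}$. Then $\partial_tF_t=\{F_t,H_N\}$. An integration by parts gives the KMS identity $\E_{\mu_N}[G\{F,H_N\}]=\E_{\mu_N}\{F,G\}$. Denote conditional expectations given $v$ by a bar, and let $\rho=d\bar\mu_N/d\bar\mu_n$. Then
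$$
\frac d{dt}\E_\pi[F_tF'_t]=\E_{\mu_N}\{F_t,\bar F'_t\}+\E_{\mu_n}\{F'_t,\rho\bar F_t\}.
$$
In the directions of the low modes,
$$
\nabla_p\bar F=\overline{\nabla_pF},\qquad\nabla_\phi\bar F=\overline{\nabla_\phi F}-\Cov(F,\nabla V|v).
$$
The terms containing two averaged gradients cancel by antisymmetry. With $e=\Pi_M\overline{\nabla_pF_t}$ and $e'=\Pi_M\overline{\nabla_pF'_t}$, there remains
$$
\int\Big(\Cov_{\mu_n}(F'_t,\ip{\nabla V_n}e|v)+\Cov_{\mu_N}(F_t,\ip{\nabla V_N}{e'}|v)+\bar F_t\ip{\nabla(\bar V_N-\bar V_n)}{e'}\Big)d\bar\mu_N .
$$
Here $\|e\|_{H^{1/2}}+\|e'\|_{H^{1/2}}\prec B$. By \eqref{bl}, the conditional standard deviations of $F_t$ and $F_t'$ are $\prec M^{-1/2}B$.

If $h=(1-\Pi_M)h$, then $\|\nabla(S_me\,S_mh)\|_1\le2\|e\|\,\|h\|_{H^1}$. By \eqref{s2} and \eqref{bl}, the conditional standard deviation of $\ip{\nabla V_m}e$ is thus $O_\prec(1)\|e\|$. The two covariances are therefore $\prec M^{-1/2}B^2$. Finally \eqref{polch} gives
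$$
\ip{\nabla(\bar V_N-\bar V_n)}{e'}=\int_n^N\Big(\E_{\mu_m}[\ip{\nabla r_m}{e'}|v]-\Cov_{\mu_m}(r_m,\ip{\nabla V_m}{e'}|v)\Big)\frac{dm}m .
$$
This is $\prec n^{-1/20}B$ by Lemma~\ref{rN}.
\end{proof}

\section{Time averages of the linearized operator}

In this section $u(t)$ is the solution of \eqref{ode} with law $\mu_N$, and $W(t)$ is evaluated along it. Let $1=\sum_a\zeta_a$ be a partition of unity on $\Omega$, indexed by dyadic $a\lesssim1$. Each $\zeta_a$ is supported where $a/2\le d\le2a$, and $|\partial^\gamma\zeta_a|\lesssim a^{-|\gamma|}$. Put $A_K=D^{-1/2}P_KS$. For a weight $\zeta$, an interval $I\subset[0,1]$ and any choice of signs, set
$$
B^\zeta_{KL}(I)=\int_Ie^{\pm itD}A_K\,\zeta W(t)\,A_Le^{\pm itD}dt .
$$
The case $K\le L$ follows from the case $K\ge L$ by transposition.

\begin{proposition}\label{avg}
There is a constant $C_0$ such that for $K\ge L$
\begin{align}
\|B^{\zeta_a}_{KL}(I)\|&\prec a^{1/40}|I|^{1/2},\label{layer}\\
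\|B^1_{KL}(I)\|&\le C_0|I|+O_\prec(L^{-1/60}|I|^{1/2}).\label{bulk}
\end{align}
\end{proposition}

We begin with an estimate on small space-time cubes. Let $\xi(t)$ be the free wave issued from $u(0)$, and $W^0(t)=3\xi(t)^2-3a_N+\beta_N$.

\begin{lemma}\label{local}
Let $\rho\le\tau\le1$ and $K\rho\gtrsim1$. Let $Q$ be a cube of side $\rho$ at distance at least $20\tau$ from $\partial\Omega$, and let $J\subset[0,\tau]$ be an interval with $|J|\le\rho$. Let $h(t,x)$ be deterministic and supported in $x\in Q$, with $|\partial_x^\gamma h|\lesssim\rho^{-|\gamma|}$. Then for $\widetilde W=W^0$ and for $\widetilde W=(W-W^0)/\tau$,
$$
\Big\|\int_Je^{\pm itD}A_K(\widetilde Wh)dt\Big\|\prec\mathfrak b,\qquad\mathfrak b=|J|^{1/2}\rho^{3/2}.
$$
\end{lemma}

\begin{proof}
Let $g(t)=(h(t)e^{\pm itD}A_Ke_k)_k$. This function has values in $\ell^2$, and $|g|\lesssim K$. For $u\in\cE_N$, with free wave $\xi$, set
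$$
F_s(u)=\int_{J\cap[s,\tau]}\int g(t)\big(3\xi(t-s)^2-3a_N+\beta_N\big)dx\,dt .
$$
Let $f$ be its Hessian, and $f_{K_1K_2}$ the restriction of $f$ to arguments of frequencies $K_1,K_2$. Expanding the square and using \eqref{triple}, we get
\begin{equation}\label{hs}
\|f_{K_1K_2}\|_{HS}^2\prec\mathfrak b^2K/\max(K,K_1,K_2).
\end{equation}
By \eqref{mean}, $|\E_\nu F_s|\prec\mathfrak b$. Proposition~\ref{conc} applied to $F_0$ gives the claim for $W^0$.

Next, differentiating $F_s(u(s))$ in $s$ gives
$$
\int_J\int g(W-W^0)=-\int_0^\tau R_s(u(s))ds,\qquad R_s=\ip{\nabla V}{\nabla_pF_s}.
$$
By stationarity it suffices to show that $R=R_s\prec\mathfrak b$ under $\mu_N$. We apply Proposition~\ref{conc}. The derivatives of odd order have mean zero. By \eqref{cov}, $\|\nabla^4R\|_{HS}\prec\|f\|_{HS}\prec\mathfrak b$.

\emph{The mean.} We have $\E_\nu R=6\iint g\sum_{K_1,K_2}m_{K_1K_2}$, where
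$$
m_{K_1K_2}=\E_\nu\big[P_{K_1}SD^{-1}\sin((t-s)D)\nabla V\cdot P_{K_2}\xi(t-s)\big].
$$
By \eqref{s3}, $\|m_{K_1K_2}\|_\infty\prec(K_1/K_2)^{1/2}$. The terms with $K_1\ge N^\eps\max(K,K_2)$ give a negligible contribution, by (L). The others are $\prec K^{1/2}$ in $L^\infty$ and contribute $|J|\rho^{3/2}\le\mathfrak b$.

\emph{The second derivative.} If one derivative falls on each factor of $R$, we get a term bounded by $\|\E_\nu W\|_\infty\|f\|_{HS}$. If both fall on $\nabla V$, we get the bilinear form
$$
(h_1,h_2)\mapsto6\int\varrho\,Sh_1\,Sh_2,\qquad\varrho=\E_\nu[\phi_N\cdot S\nabla_pF_s].
$$
By \eqref{cov} and Schur's product theorem, its Hilbert--Schmidt norm is at most $C\|\varrho\|_{\dot H^{-1/2}(\R^3)}$. The contribution of $Y$ to $\varrho$ is $\prec\|f\|_{HS}$ in $L^2$, since $\|Y_N\|_\infty\prec1$ and $DY$ has covariance $O_\prec(1)$. The contribution of $X$ is
$$
\varrho^0(x)=6\iint g(t,y)\,(\mathsf G_{t-s}\odot\sC_{t-s})(x,y)\,dy\,dt,\qquad\mathsf G_t=S^2D^{-1}\sin(tD).
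$$

In terms of $f$, the block $(K_1,K_2)$ of $\varrho^0$ is $\sum f_{ij}\lambda_j^{-1}Se_i\,Se_j$. Apply the Cauchy--Schwarz inequality in the index of lower frequency, with $\sum_{\lambda_j\le K}e_j^2\lesssim K^3$. This bounds the $L^2$ norm of the block by $C\min(K_1,K_2)^{1/2}\|f_{K_1K_2}\|_{HS}$. Hence, by \eqref{hs},
\begin{equation}\label{rho2}
\|\varrho^0\|\prec K^{1/2}\mathfrak b .
\end{equation}

Suppose first that $K\le N^\eps/\rho$. By \eqref{disp}, $\int|\mathsf G_{t-s}\odot\sC_{t-s}|dx\prec1$ for $y\in Q$. Thus $\|\varrho^0\|_1\prec|J|K\rho^3$. Interpolating with \eqref{rho2} gives $\|\varrho^0\|_{3/2}\prec N^\eps\mathfrak b$, and $L^{3/2}\subset\dot H^{-1/2}$.

Suppose next that $K\ge N^\eps/\rho$. By \eqref{rho2}, it suffices to show that the Euclidean frequencies of $\varrho^0$ below $\Lambda=KN^{-\eps/2}$ are negligible. Let $\psi$ be bounded, with Fourier support in $\{|\eta|\le\Lambda\}$. Since $N\tau\gtrsim N^\eps$, finite propagation speed shows that for $y\in Q$ the kernel $\mathsf G_{t-s}(x,y)$ equals $\mathsf G^0_{t-s}(x-y)\chi(|x-y|/4\tau)$, up to an error which is negligible with all its derivatives. In the integral
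$$
\Psi(y)=\int(\mathsf G_{t-s}\odot\sC_{t-s})(x,y)\psi(x)dx
$$
we substitute $x=y+z$ and use the last bound in \eqref{disp}. This gives $|\partial^\gamma\Psi|\le C_\gamma N^C\Lambda^{|\gamma|}$ on $Q$. By (L), $\int g\Psi$ is negligible.
\end{proof}

We now sum over cubes. Let $h(t)=e^{\pm itD}A_Lh_0$, and let $\cM f=L^3(1+L|\cdot|)^{-m}*|f|$ with $m$ large. Keep the assumptions on $\rho,\tau,K,J$, and suppose $\rho L\le1$. Let $\zeta$ be smooth at scale $\rho$ and supported where $d\ge30\tau$, and let $\Sigma$ be the $2\rho$-neighbourhood of its support. Set $\eta=\sup_\Sigma\min(1,Ld)$. Then for all $t_*\in J$, uniformly in $h_0$,
\begin{equation}\label{sum}
\Big\|\int_Je^{\pm itD}A_K(\zeta\widetilde Wh)dt\Big\|\le O_\prec(1)\,\eta\,|J|^{1/2}\|\cM h(t_*)\|_{L^2(\Sigma)},
\end{equation}
up to a negligible multiple of $|J|^{1/2}\|h_0\|$.

Indeed, write $\zeta=\sum\zeta_Q$ over cubes of side $\rho$ and centre $x_Q$. We have $h(t,x)=\int k(t,x,y)h(t_*,y)dy$, where $k$ is the kernel of $e^{\pm i(t-t_*)D}$ times a cut-off at frequency $L$. As $L|t-t_*|\le1$, this kernel satisfies \eqref{k0}. For each $y$, Lemma~\ref{local} applies to $\zeta_Qk(\cdot,\cdot,y)$ divided by $\eta L^3(1+L|x_Q-y|)^{-m}$. The cube $Q$ thus contributes $O_\prec(1)\eta\,\mathfrak b\,\cM h(t_*,x_Q)$. By Lemma~\ref{kernel}, the contributions of cubes at distance more than $N^\eps\rho$ are orthogonal up to a negligible error. This gives \eqref{sum}.

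\begin{proof}[Proof of Proposition~\ref{avg}]
We fix a small constant $c_0$ and take $\|h_0\|=1$. By stationarity, the estimates above apply to time windows starting at any time. The layers $a\le N^{-3}$ are trivially acceptable, by the boundary condition.

\emph{Step 1: thin layers, $a\le L^{-3/4}$.} Put $b=4a+N^\eps/L$. Up to a negligible error, $\|\cM h\|_{L^2(d\le3a)}\lesssim\|h\|_{L^2(d\le b)}$. By Lemma~\ref{rellich},
\begin{equation}\label{mass}
\int_I\|h(t)\|_{L^2(d\le b)}dt\lesssim L^{-1/2}|I|^{1/2}(b^3L^2)^{1/2}.
\end{equation}

Suppose $K\le1/a$, so that $b\lesssim N^\eps/L$. For $g=A_Kg_0$ with $\|g_0\|=1$, \eqref{s2} and \eqref{k0} give
$$
\Big|\int W\zeta_ahg\Big|\prec a^{-1}\cdot aL\|\cM h\|_{L^2(d\le3a)}\cdot aK^{1/2}.
$$
By \eqref{mass}, $\|B^{\zeta_a}_{KL}(I)\|\prec aK^{1/2}|I|^{1/2}\le a^{1/2}|I|^{1/2}$.

Suppose $K\ge1/a$. We use \eqref{sum} with $\rho=\tau=c_0\min(a,1/L)$, for which $\eta\lesssim\min(1,aL)$. If $|I|\le\rho$, we get $\eta L^{-1/2}|I|^{1/2}\lesssim a^{1/2}|I|^{1/2}$. Otherwise we cut $I$ into windows of length comparable to $\rho$, average over $t_*$ and use \eqref{mass}. This gives
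$$
\eta(\rho L)^{-1/2}(b^3L^2)^{1/2}|I|^{1/2}.
$$
The factor in front of $|I|^{1/2}$ is $\prec a^{1/2}$ if $a\le1/L$. It is $\prec a^{3/2}L\le a^{1/6}$ if $1/L\le a\le L^{-3/4}$. Thus \eqref{layer} holds for thin layers.

\emph{Step 2: away from the boundary.} Let $a\ge L^{-3/4}$, and let $\zeta$ be $\zeta_a$ or $\sum_{a'\ge a}\zeta_{a'}$. Put $\tau=c_0L^{-4/5}$ and $\ell=L^{9/10}$, and first let $I\subset[0,\tau]$. By \eqref{sum} with $\rho=c_0/L$, replacing $W$ by $W^0$ in $B^\zeta_{KL}(I)$ costs $O_\prec(\tau|I|^{1/2})$. Call $T$ the resulting operator.

Let $\sS$ be the convolution with an even smooth probability density at scale $c_0/\ell$. Let $\zeta'$ be a cut-off at scale $a$, equal to $1$ on the $2\tau$-neighbourhood of the support of $\zeta$. Set
$$
b_K(t)=\sS\,\zeta\xi(t)A_K,\qquad b'_L(t)=\sS\,\zeta'\xi(t)A_L,\qquad T^\flat=6\int_Ie^{\pm itD}b_K^*b_L'e^{\pm itD}dt .
$$
We claim that
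\begin{equation}\label{claim}
\|b_K\|+\|b_L'\|\le C+O_\prec(L^{-1/20}),\qquad\|T-T^\flat\|\prec L^{-17/40}|I|^{1/2}.
\end{equation}

Write $\xi(t)=\sum u_i\xi_i(t)$ in an orthonormal basis of $\cE_N$, so that $\sum_i\xi_i(t)\otimes\xi_i(t')=\sC_{t-t'}$. The operator $b_K$ is given by a tensor with an output index $m$, an input index $k$ and the index $i$. Denote by $[m],[k],[i]$ the norms of the flattenings which isolate one index. Then
\begin{equation}\label{three}
[m]^2\le\|C_N\odot A_K^2\|\lesssim1,\qquad[k]^2\lesssim K^{-1}\|C_N\odot\sS^2\|\lesssim\frac\ell K,\qquad[i]^2\lesssim\frac{\ell^3}{K^3}.
\end{equation}
The first two bounds are Schur's test. For the third, $[i]$ is at most the supremum of $\|A_K\,\zeta f\,\sS\|_{HS}$ over $\|f\|_{H^1}\le1$. Split $f$ at frequency $K$. The high part has $L^2$ norm at most $1/K$. For the low part we use $\|A_Kw\|\lesssim K^{-21/2}\|\Delta^5w\|$ and $\ell^{10}\le K^9$. The same bounds hold for $b'_L$.

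A flattening of a contraction of two tensors is a composition of flattenings of these tensors. The flattenings of the Hessian of $b_Kb_K^*$ are thus bounded by $[m][k]$, $[k]^2$ or $[i]^2$. Its mean under $\nu$ has norm at most $C+O_\prec(1/K)$, by \eqref{three} and \eqref{mean}. Proposition~\ref{conc} gives the first part of \eqref{claim}.

We apply the same proposition to $T-T^\flat$. By \eqref{mean} and \eqref{three} its mean is $\prec|I|\ell/L$. Omitting the factors $e^{\pm itD}$, its Hessian is
$$
6\int_IA_K\,\zeta\,\big(\xi_i\xi_j-\xi_i\sS^2\xi_j-\xi_j\sS^2\xi_i\big)A_L\,dt .
$$
Suppose that $i$ and $j$ are on the same side of the flattening. The first term then has norm $\prec(|I|/L)^{1/2}$, by Schur's test and \eqref{triple}, exactly as in \eqref{hs}. The other two have norm $\lesssim|I|(\ell/L)^{1/2}$ by \eqref{three}.

Suppose now that $i$ is with the rows and $j$ with the columns. The third term has norm $\lesssim|I|\ell/L$, since it is bounded by the product of the two norms $[k]$. The first two terms give the form
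$$
6\int_I\ip{\mathsf R_K(t)x}{\zeta(1-\sS^2)\mathsf R_L(t)x'}dt,\qquad\mathsf R_K(t)x=\sum x_{ki}\,(A_Ke^{\pm itD}e_k)\,\xi_i(t).
$$
Here $\|\mathsf R_K(t)\|^2=\|C_N\odot A_K^2\|\lesssim1$, and $\mathsf R_L(t)\mathsf R_L(t')^*=\mathsf k_{t-t'}$ with $\mathsf k_t=(A_L^2e^{\pm itD})\odot\sC_t$.

Let $1/L\le|t|\le\tau$. By Lemma~\ref{kernel} and \eqref{disp}, on the support of $\zeta'$ the operator $\mathsf k_t$ is a radial convolution $k^0(|x-y|)$, up to an error of norm $\prec\tau/a$. Since $|\sC_t^0|\prec1/|t|$, we have $\int|k^0(r)|\,r\,dr\prec1/|t|$. The Fourier transform of $k^0$ at frequency $\eta$ is therefore $\prec(|t||\eta|)^{-1}$, while the symbol of $1-\sS^2$ is $O(|\eta|/\ell)$. Hence
$$
\int_{-\tau}^\tau\|\zeta(1-\sS^2)\mathsf k_t(1-\sS^2)\zeta\|dt\prec L^{-1}+\ell^{-1}+\tau^2/a\lesssim L^{-17/20}.
$$
By the $TT^*$ argument the form has norm $\prec|I|^{1/2}L^{-17/40}$. As $|I|(\ell/L)^{1/2}\le|I|^{1/2}L^{-9/20}$, the claim \eqref{claim} is proved.

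For a general $I$ we sum over windows of length at most $\tau$, and obtain
\begin{equation}\label{flat}
B^\zeta_{KL}(I)=\sum_{\text{windows}}T^\flat+O_\prec(L^{-1/40}|I|^{1/2}).
\end{equation}
Take $a$ comparable to $L^{-3/4}$ and $\zeta=\sum_{a'\ge a}\zeta_{a'}$. Then \eqref{flat}, \eqref{claim} and Step~1 give \eqref{bulk}.

\emph{Step 3: thick layers.} It remains to prove \eqref{layer} for $a\ge L^{-3/4}$. We may assume that $a$ is small. By \eqref{flat} and \eqref{claim} it suffices to show that
\begin{equation}\label{iso}
\int_I\|\sS(\zeta'\xi h)\|dt\prec a^{1/16}|I|^{1/2},
\end{equation}
where $\xi$ is the free wave of the current window. Cut $\zeta'$ into pieces $\zeta_Q$ supported in cubes of size comparable to $a$. The functions $\sS(\zeta_Q\xi h)$ have boundedly overlapping supports.

Fix $Q$, and choose coordinates in which $\nabla d=(1,0,0)+O(a)$ on $Q$. Put $\theta=a^{1/8}\gtrsim\ell/L$. Split $\zeta_Qh=f_1+f_2$, where $\hat f_1$ is supported in $|\eta_1|\le\theta L$, $\|f_1\|\le\|\zeta_Qh\|$ and $\|f_2\|\lesssim\|\partial_1(\zeta_Qh)\|/(\theta L)$. Up to negligible errors, only the frequencies $|\eta|\le N^\eps L$ of $\xi$ contribute to $\sS(\xi f_2)$. Only those which also satisfy $|\eta_1|\le N^\eps\theta L$ contribute to $\sS(\xi f_1)$. By \eqref{s1}, smooth projections of $\xi$ on these two regions have sup norms $\prec N^\eps L^{1/2}$ and $\prec N^\eps(\theta L)^{1/2}$. Using $a^{-1}\le La^{1/3}$ and summing over $Q$, we get
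$$
\|\sS(\zeta'\xi h)\|\le O_\prec(L^{1/2})\Big(\big(\theta^{1/2}+\theta^{-1}a^{1/3}\big)\|h\|+(\theta L)^{-1}\|\partial_\nu h\|_{L^2(d\le4a)}\Big).
$$
Since $\|h\|\lesssim L^{-1/2}$, Lemma~\ref{rellich} gives \eqref{iso}. This proves Proposition~\ref{avg}.
\end{proof}

\section{Local theory for the linearized equation}

We fix exponents $0<\eps\ll\delta\ll\kappa\ll\alpha\ll1$, each small enough in terms of the larger ones, and with $\eps\ll\delta|\sigma+1/2|$. The constants $C$ in the exponents below do not depend on them. Let $n\le N\le n^{3/2}$, and put
$$
\Pi=\Pi_{n^\delta},\qquad\zeta^\circ=\sum_{a\ge n^{-\alpha}}\zeta_a .
$$
We identify $\cH$ with $L^2(\Omega;\mathbb C)$ by $z=D^{1/2}w+iD^{-1/2}\partial_tw$. The linearization of \eqref{ode} reads
\begin{equation}\label{lin}
\partial_tz=-iDz-iD^{-1/2}SW(t)SD^{-1/2}\operatorname{Re}z .
\end{equation}
Let $U(t_2,t_1)$ be its propagator, and $U^\circ(t_2,t_1)$ the propagator obtained when $W$ is replaced by $\zeta^\circ W$. Both are symplectic. Let $\Lambda_t$, $\Lambda_t^\circ$ and $\Lambda_t^{\rm lo}$ be the suprema of $\|U\|$, $\|U^\circ\|$ and $\|\Pi U\Pi\|$ over $t_1,t_2\in[0,t]$. These are functions of $u(0)$. We introduce $U^\circ$ because its derivative with respect to $u(0)$ can be estimated by interior Strichartz estimates.

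Let $\cQ_t$ be the least $Q\ge1$ such that, for all $K\ge L$, $j$, $I\subset[0,t]$ and $s\in[0,t]$,
\begin{gather*}
\|B^1_{KL}(I)\|\le C_0|I|+QL^{-1/60}|I|^{1/2},\qquad\|B^{1-\zeta^\circ}_{KL}(I)\|\le Qn^{-\alpha/40}|I|^{1/2},\\
\|\phi_N(s)\|_{C^{-1/2}}\le Q,\qquad\|P_Ku(s)\|_\cH\le QK,\qquad|\ip{\nabla V(\phi(s))}{e_j}|\le Q .
\end{gather*}
By Lemma~\ref{static} and Proposition~\ref{avg}, $\cQ_1\prec1$ under $\mu_N$.

\begin{lemma}\label{det}
Suppose that $t\le1$, $\cQ_t\le2n^\eps$, and $n$ is large. Then for $t_1,t_2\in[0,t]$:
\begin{enumerate}
\item $\|U(t_2,t_1)-e^{-i(t_2-t_1)D}\|\le n^{2\eps}|t_2-t_1|^{1/2}$ if $|t_2-t_1|\le n^{-5\eps}$, and the same holds for $U^\circ$;
\item $\|U(t_2,t_1)-U^\circ(t_2,t_1)\|\le n^{-\alpha/50}\Lambda_t\Lambda_t^\circ$;
\item $\Lambda_t\le n^{C(\delta+t)}\Lambda_t^{\rm lo}$;
\item the derivative of $U^\circ(t_2,t_1)$ with respect to $u(0)\in\cH$ has norm at most $n^{C\alpha}\Lambda_t(\Lambda_t^\circ)^2$.
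\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $y=e^{itD}z$, equation \eqref{lin} becomes $y'=b(t)y$, and $\int_Ib$ is a sum of operators $B^1_{KL}(I)$. The first part of Lemma~\ref{young} gives (1). In particular any solution satisfies $\|y\|_{C^{1/2}}\le n^{C\eps}\sup\|y\|$. Duhamel's formula and the second part of Lemma~\ref{young} give (2).

For (3), let $b^{\rm hi}=(1-\Pi)b(1-\Pi)$. Each row of blocks has $O(\log n)$ entries, so
$$
\Big\|\int_Ib^{\rm hi}\Big\|\le C|I|\log n+n^{-\delta/70}|I|^{1/2}.
$$
Apply Lemma~\ref{young} with $\tau=n^{-\delta/35}$ and $\varkappa=C\tau^{1/2}\log n$. The propagator of $b^{\rm hi}$ over a time $\tau$ has norm at most $1+C\tau\log n$. Over $[0,t]$ it is therefore bounded by $2n^{Ct}$.

The low modes enter the equation of the high modes only through $\operatorname{Re}\Pi z$, whose time derivative is $D\operatorname{Im}\Pi z$. An integration by parts gives $\|\int_Ib\,\Pi y\|\le n^{2\delta}|I|^{1/2}\sup\|\Pi y\|$. By Duhamel's formula and Lemma~\ref{young}, every solution satisfies
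\begin{equation}\label{hi}
\sup_{[0,t]}\|(1-\Pi)z\|\le n^{C(\delta+t)}\Big(\|(1-\Pi)z(t_1)\|+\sup_{[0,t]}\|\Pi z\|\Big).
\end{equation}
Applied to low frequency data, this bounds $(1-\Pi)U\Pi$ by $n^{C(\delta+t)}\Lambda^{\rm lo}_t$. Since $U^{-1}=-iU^Ti$, the same bound holds for $\Pi U(1-\Pi)$. A second use of \eqref{hi} gives (3).

For (4), a matrix element of the derivative is a time integral of $6\int\zeta^\circ\phi_N\,Sw_1\,Sw_2\,Sw_3$. Here $w_1$ solves \eqref{lin}, and $w_2,w_3$ solve the equation with potential $\zeta^\circ W$. Let $\zeta'$ be an interior cut-off at scale $n^{-\alpha}$ which equals $1$ on the support of $\zeta^\circ$. The Strichartz estimate in $\R^3$ and finite propagation speed give
$$
\|\zeta'e^{\pm itD}f\|_{L^4([0,1]\times\Omega)}\le n^{C\alpha}\|f\|_{H^{1/2}}.
$$
A path $y$ of class $C^{1/2}$ is a sum over $k\ge0$ of step functions with $2^k$ steps of size $O(2^{-k/2})$. The same estimate therefore holds for $Sw_i$, with the loss $n^{C\eps}$ and with $\sup\|z_i\|$ on the right. Finally
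$$
\|\Delta_K(f_1f_2f_3)\|_1\lesssim K^{-1/2}\sum_i\|f_i\|_{H^{1/2}(\R^3)}\prod_{j\ne i}\|f_j\|_4 ,
$$
and $\|\phi_N\|_{C^{-1/2}}\le2n^\eps$. This proves (4).
\end{proof}

We can now pass from the truncation $n$ to the truncation $N$. Primes refer to the flow $\Phi_n$, for which all the above holds with $N=n$.

\begin{proposition}\label{step}
There are $T_*,c>0$ with the following property. Let $n$ be large, $n\le N\le n^{3/2}$ and $T\le T_*$. Let $(u(0),u'(0))$ have law $\pi$. Outside an event of probability at most $n^{-\alpha/300}$, the inequality $\Lambda'_T\le n^\kappa$ implies
$$
\Lambda_T\le n^{4\kappa/3},\qquad\sup_{0\le t\le T}\|u(t)-u'(t)\|_{\cH^\sigma}\le n^{-c}.
$$
\end{proposition}

\begin{proof}
Put $A=n^{4\kappa/3}$. Fix $t\le T$, and define a function of the initial datum by
$$
\vartheta_t=\chi(\cQ_t/2n^\eps)\,\chi(\Lambda^\circ_t/16A).
$$
On its support $\Lambda_t\le32A$, by Lemma~\ref{det}(2). The gradient of $\vartheta_t$ is at most $N^C$ everywhere. By Lemma~\ref{det}(4) it is at most $n^{C\alpha}$ outside the set $\{\cQ_t\ge n^\eps\}$, which has negligible measure.

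Let $e,e'$ belong to a real orthonormal basis of $\Pi\cH$, and let $t_1,t_2\in[0,t]$. Set
$$
g_1=\ip e{u(t_2)}_\cH,\qquad g_2=\ip e{U^\circ(t_2,t_1)e'}_\cH .
$$
On the support of $\vartheta_t$, these functions and their gradients are at most $n^{C\alpha}$.

For $s\in[0,t]$, let $\pi_s$ be the law of $(u(0),u'(0))$ when $(u(s),u'(s))$ has law $\pi$. Write $\Theta=\vartheta_t\vartheta'_t$. We expand the squares below and apply Proposition~\ref{kms} on $[-t,0]$ to the functions $\vartheta_t^lg_i^k$, with $B=n^{C\alpha}$. It shows that
\begin{equation}\label{move}
\E_{\pi_s}[\Theta(g_1-g_1')^2]\ \text{ and }\ \E_{\pi_s}[\Theta^2(g_2-g_2')^2]\ \text{ oscillate by at most $n^{-1/30}$ for }s\in[0,t].
\end{equation}
The first quantity vanishes at $s=t_2$, since the low modes agree under $\pi$. It is thus at most $n^{-1/30}$ for all $s$.

We estimate the second at $s=t_1$. Let $\partial$ be the derivative obtained by shifting both $u(t_1)$ and $u'(t_1)$ in the direction $e'$. Then $\partial g_1=\ip e{U(t_2,t_1)e'}_\cH$. By Lemma~\ref{det}(2), this equals $g_2+O(n^{-\alpha/50}A^2)$ on the support of $\Theta$, and likewise for $g'_1$. With $\Psi=\Theta^2(g_2-g_2')$ we obtain
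$$
\E_{\pi_{t_1}}[\Theta^2(g_2-g'_2)^2]=-\E_{\pi_{t_1}}\big[(g_1-g_1')(\partial\Psi+\Psi\,\partial\log\pi)\big]+O(n^{-\alpha/50}A^3).
$$
The logarithmic derivative of the density of $\pi$ is $-\partial H_N-\partial H_n+\E_{\mu_n}[\partial H_n|v]$. It is $\prec n^{C\delta}$ by Lemma~\ref{static}. Hence $|\partial\Psi+\Psi\,\partial\log\pi|\le\Theta\,O_\prec(n^{C\alpha})$. By the Cauchy--Schwarz inequality, the expectation on the right is $O(n^{-1/60+C\alpha})$. Using \eqref{move} again, both quantities in \eqref{move} are at most $n^{-\alpha/60}$ at $s=0$.

Let $t,t_1,t_2$ run over a uniform grid of $[0,T]$, of mesh at most $n^{-10\kappa}$ and with $O(n^{10\kappa})$ points. There are at most $n^{C\kappa}$ choices of $(t,t_1,t_2,e,e')$. By Markov's inequality, outside an event of probability at most $n^{-\alpha/300}$ we have $\cQ_1,\cQ_1'\le n^\eps$ and, for all these choices,
\begin{equation}\label{close}
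\vartheta_t\vartheta_t'=1\quad\Longrightarrow\quad|g_1-g_1'|+|g_2-g_2'|\le2n^{-\alpha/200}.
\end{equation}

We work outside this event and assume $\Lambda'_T\le n^\kappa$. Then $\vartheta'_t=1$ for all $t\le T$. Let us show by induction along the grid that $\Lambda_t\le A$. If this holds at the grid point preceding $t$, then Lemma~\ref{det}(1) gives $\Lambda_t\le2A$, and so $\vartheta_t=1$. By \eqref{close} and Lemma~\ref{det}(2), $\|\Pi U(t_2,t_1)\Pi\|\le n^\kappa+3$ at grid points. By Lemma~\ref{det}(1), $\Lambda_t^{\rm lo}\le2n^\kappa$. Then Lemma~\ref{det}(3) gives
$$
\Lambda_t\le2n^{\kappa+C(\delta+T_*)}\le A,
$$
provided $T_*$ is a small multiple of $\kappa$. This closes the induction.

Finally, \eqref{close} shows that $\Pi(u-u')$ is $O(n^{C\delta-\alpha/200})$ at grid points. Its time derivative is $O(n^{C\delta})$, and the remaining modes of $u$ and $u'$ are $O(n^{\eps+\delta(\sigma+1/2)})$ in $\cH^\sigma$. Both facts follow from $\cQ_1,\cQ'_1\le n^\eps$.
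\end{proof}

\section{Global existence on a set of full $\mu$ measure}

By \eqref{tv}, for each $M$ the law of $\Pi_Mu$ under $\mu_N$ converges in total variation. These limits are consistent and define a probability measure $\mu$. By \eqref{s1} and \eqref{tv}, $\mu(\|P_Ku\|_\cH>K^{1+\eps})\lesssim K^{-1/25}$. Hence $\mu$ is carried by $\cH^\sigma$.

Let $u_0$ have law $\mu$. Given $u_0$, draw independently for each large integer $N$ a datum $u_N(0)$ from $\mu_N$ conditioned on $\Pi_{M(N)}u=\Pi_{M(N)}u_0$. Let $u_N(t)=\Phi_N(t)u_N(0)$. By \eqref{tv}, the law of $u_N(0)$ is within $CN^{-1/25}$ of $\mu_N$ in total variation. By \eqref{s1}, $u_N(0)\to u_0$ in probability in $\cH^\sigma$. Therefore $\mu_N\to\mu$ weakly. Moreover, for $n<N\le n^{3/2}$, the law of $(u_N(0),u_n(0))$ is within $Cn^{-1/25}$ of $\pi$.

\begin{proposition}\label{lwp}
Let $n_0$ be large and $T_0=n_0^{-5\eps}$. There are a Borel set $G\subset\cH^\sigma$ with $\mu(G)\ge1-Cn_0^{-\alpha/300}$, and a Borel map $\Psi:G\to C([0,T_0],\cH^\sigma)$, with the following property.

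Let $\tilde u_N$ be solutions of \eqref{ode} whose data have laws $\mu_N$. Suppose that $\tilde u_N(0)\to\tilde u_0$ in probability on an event $\mathcal O$. Then the law of $\tilde u_0$ restricted to $\mathcal O$ is at most $\mu$, and $\tilde u_N\to\Psi(\tilde u_0)$ in probability on $\mathcal O\cap\{\tilde u_0\in G\}$.
\end{proposition}

\begin{proof}
Set $n_{j+1}=\lfloor n_j^{3/2}\rfloor$, and let $\Lambda^{(j)}$ be the quantity $\Lambda_{T_0}$ for the solution $u_{n_j}$. By Lemma~\ref{det}(1), $\Lambda^{(0)}\le2$ except with probability $Cn_0^{-1/25}$. By Proposition~\ref{step} and induction, $\Lambda^{(j)}\le n_j^\kappa$ for all $j$, except with probability $Cn_0^{-\alpha/300}$.

The event that $\Lambda^{(j)}\le n_j^\kappa$ for all large $j$ is a tail event for the variables $u_{n_j}(0)$. These are independent given $u_0$. Up to a null set the event is therefore of the form $\{u_0\in G\}$, and $G$ has the required measure. On this event, Proposition~\ref{step} and the Borel--Cantelli lemma show that $u_{n_j}$ converges almost surely in $C([0,T_0],\cH^\sigma)$. The limit is tail measurable, so it is a function $\Psi(u_0)$. One more use of Proposition~\ref{step}, with $n_j<N<n_{j+1}$, gives
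\begin{equation}\label{conv}
u_N\to\Psi(u_0)\quad\text{in probability on }\{u_0\in G\}.
\end{equation}

We turn to $\tilde u_N$. The bound on the law of $\tilde u_0$ follows from $\mu_N\to\mu$. Let $\eta>0$. By Lusin's theorem, $\Psi$ is continuous on a compact set $G'\subset G$ with $\mu(G\setminus G')\le\eta$. Extend it to a continuous map $\Psi'$ on $\cH^\sigma$. Choose a closed neighbourhood $G''$ of $G'$ with $\mu(G''\setminus G')\le\eta$. From \eqref{conv} and $u_N(0)\to u_0$ we get
$$
\limsup_{N\to\infty}\mu_N\Big\{u\in G'':\sup_{0\le t\le T_0}\|\Phi_N(t)u-\Psi'(u)(t)\|_{\cH^\sigma}>\eta\Big\}\le\eta .
$$
On $\mathcal O\cap\{\tilde u_0\in G'\}$ we have $\tilde u_N(0)\in G''$ with probability tending to one, and $\Psi'(\tilde u_N(0))\to\Psi(\tilde u_0)$ in probability. Letting $\eta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $\tilde u_N(0)$ have law $\mu_N$ and converge in probability to $u_0$. By invariance, $\tilde u_N(kT_0)$ has law $\mu_N$ for every $k$. We may thus apply Proposition~\ref{lwp} successively at the times $0,T_0,2T_0,\dots$, each step removing an event of probability at most $1-\mu(G)$. It follows that $\tilde u_N$ converges in probability in $C([0,T],\cH^\sigma)$ to a function of $u_0$, built by iterating $\Psi$, for $u_0$ outside a set of measure at most
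$$
C(1+T/T_0)\,n_0^{-\alpha/300}\le C(1+T)\,n_0^{5\eps-\alpha/300}.
$$
This tends to $0$ as $n_0\to\infty$. Limits in probability are unique, so the functions obtained for different $n_0$ and $T$ agree almost everywhere. They define $\Phi(t)u_0$ for $t\ge0$, independently of the choice of the data $\tilde u_N(0)$. Negative times are obtained by the symmetry $p\mapsto-p$.

For each $t'$, the variable $\tilde u_N(t')$ has law $\mu_N$ and converges in probability to $\Phi(t')u_0$. Hence $\Phi(t')$ preserves $\mu$. Taking $\tilde u_N(t')$ as new data gives $\Phi(t+t')=\Phi(t)\Phi(t')$ almost everywhere. The theorem is proved.
\end{proof}

\end{document}
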